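\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}

\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}[cor]{Proposition}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{them}[cor]{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[cor]{Definition}
\newtheorem{remark}[cor]{Remark}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cross}{{\rm Cross}}
\newcommand{\Ring}{{\rm Ring}}
\newcommand{\Jump}{{\rm Jump}}

\begin{document}

\title[Temperley-Lieb heights and the loop $O(n)$ model]
{Temperley-Lieb heights, reflection positivity\\ and exponential decay in the loop $O(n)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the loop $O(n)$ model on the hexagonal lattice using a height presentation of the Temperley-Lieb algebra. We prove that for every $n>2$ and every edge weight $0<x<\infty$, the length of the loop through a given vertex has an exponential tail in every periodic Gibbs measure, at a rate which depends only on $n$. This establishes, in infinite volume, the behavior predicted by Bl\"ote and Nienhuis, previously known for large $n$ and for small $x$. The main step is a Gaussian bound for a local observable which has mean zero on every closed loop, and which represents the endpoint of an edge of the chromatic algebra.
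\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Loop models are among the most direct points of contact between statistical mechanics and the Temperley-Lieb algebra. The basic example is the loop $O(n)$ model \cite{DMNS}, a random collection of disjoint loops on the hexagonal lattice, in which each loop has weight $n$ and each edge has weight $x$. The value $n=2$ is special in the algebra: the trace pairing is positive definite for $n\geq 2$, and is positive semidefinite only for a discrete set of smaller values \cite{J}. The same value is expected to divide the phase diagram. For $n\leq 2$ Nienhuis \cite{N} predicted that loops appear on all scales once $x$ reaches a critical value. For $n>2$ the prediction of Bl\"ote and Nienhuis \cite{BN} is that the lengths of loops have exponential tails for {\em all} $x>0$. We refer to \cite{PS}, \cite{DGPS}, \cite{GHZ} for accounts of this conjecture.

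Two parts of the region $n>2$ have been understood. Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS} proved exponential decay for all $x$ when $n$ is sufficiently large. Glazman and Manolescu \cite{GM} proved it for $n>1$ and $x<1/\sqrt3+\epsilon(n)$. In addition, for $nx^2\leq 1$ there is a dichotomy between exponential decay and loops on all scales \cite{DGPS}. The analogous conjecture for the spin $O(n)$ model on the square lattice was recently proved in \cite{O1}, see also \cite{DHY}, but results do not transfer between the two models. One difficulty in the loop model is that no correlation inequalities are known for large $x$. Another is that a transition of hard hexagon type is expected inside the region $n>2$ \cite{GBW}, and is known to occur for large $n$ \cite{DPSS}. So the Gibbs measure need not be unique, and local observables need not have exponentially decaying correlations.

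The purpose of this paper is to prove exponential decay of loop lengths in the whole region $n>2$, $0<x<\infty$. The result, theorem \ref{main theorem}, holds in every periodic Gibbs measure, with a rate independent of $x$. In large boxes it holds for arbitrary boundary conditions, on average over the position of the vertex. We do not obtain an estimate at each individual vertex of an arbitrary finite domain; see section \ref{sec:questions}.

Our starting point is the approach of Fendley and Krushkal \cite{FK} to the chromatic polynomial. They evaluate one trace in several geometric presentations, and use each presentation for the properties which it makes visible. Two of their observations are relevant here. The first is that gluing a picture to its mirror image defines a positive inner product, so that the Cauchy-Schwarz inequality bounds an arbitrary picture in terms of symmetric ones. The second is that an edge of the chromatic algebra may be realized as a pair of Temperley-Lieb strands carrying the Jones-Wenzl projector, and that a graph with a bridge evaluates to zero. We use a presentation of the loops as level lines of a height function. In this presentation a chromatic edge is allowed to end, and its endpoint is a local observable $g$. The bridge relation says that $g$ has mean zero on every closed loop.

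The proof has three steps. We first add $\eps g$ to the interaction, construct a state which is reflection positive in all three directions of the lattice, and show that in this state long level lines are rare. The assumption $n>2$ enters through a bounded martingale of the heights. It makes a large loop visible to local observables, and we show that reflection positivity in three directions does not allow this. Secondly, we deduce that the pressure of the perturbed model exceeds the original one by at most $C\eps^2$. This is a statement about partition functions, so it does not depend on a choice of state. Finally, it implies a Gaussian bound for sums of $g$, which we test against a long loop on a scale where the loop is either dense or nearly straight.

Several of the ingredients have a long history. The height presentation is of the type introduced by Pasquier \cite{P}, extending the construction of Baxter, Kelland and Wu \cite{BKW}; real turning weights were used by Ray and Spinka \cite{RS} for the Potts model with $Q>4$. The Hilbert spaces in section \ref{sec:norms} are those of Osterwalder and Schrader \cite{OS}. Proposition \ref{chessboard} is a chessboard estimate \cite{FILS}, and proposition \ref{gradient} is a relative of the infrared bound \cite{FSS}. Biskup and Koteck\'y \cite{BK} used chessboard estimates to study all periodic Gibbs measures at once. Reflection positivity and spectral representations have recently been applied to critical height functions in \cite{DKLM}, \cite{ADHLM}, \cite{O2}, and mirrors in several directions are combined in \cite{ADHLM}, \cite{Q}. The search for a straight scale in lemma \ref{test functions} is a simple case of an idea of P.~Jones \cite{PJ}.

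In section \ref{sec:loops} we state the theorem and introduce the heights and the observable $g$. Section \ref{sec:pressure} concerns the pressure and constructs the reflection positive states. The norms associated with these states are studied in section \ref{sec:norms}, and are applied to bounded functions of the height in section \ref{sec:bounded} and to level lines in section \ref{sec:lines}. The Gaussian bound is established in section \ref{sec:gaussian}, and the proof of the theorem is completed in section \ref{sec:lengths}. Section \ref{sec:questions} lists some open questions.

\section{Loops, heights and the Temperley-Lieb algebra}
\label{sec:loops}

We use the coordinates $\TT=\{v\in\ZZ^3:v_1+v_2+v_3=0\}$ on the triangular lattice, drawn with edges of unit length and with the lines $v_1={\rm const}$ horizontal. The {\em sites} of $\TT$ are the faces of the hexagonal lattice, and the {\em triangles} $T$ of $\TT$ are its vertices. The graph distance is $|v|=\max_j|v_j|$. We extend this norm to the plane and denote its closed balls by $B(z,r)$. Let $\Lambda_L=\{v\in\TT:0<v_1,v_2<L\}$. This is the set of interior sites of a rhombus made of $2L^2$ triangles.

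A {\em loop configuration} $\omega$ is a subgraph of the hexagonal lattice in which all degrees are $0$ or $2$. Denote by $\gamma_T$ the loop or infinite path through $T$, and by $|\gamma_T|$ its length, which is zero if $T$ is isolated. Given a configuration $\xi$, consider the configurations which differ from $\xi$ only on the edges bordering faces in $\Lambda_L$. The measure $\PP^\xi_L$ gives each of them a probability proportional to
$$x^{\#\,{\rm edges}}\; n^{\#\,{\rm loops}},$$
where only the edges and finite loops bordering a face in $\Lambda_L$ are counted. We write $\PP_L$ when $\xi$ is empty. A {\em Gibbs measure} has these measures and their translates as its conditional distributions.

\begin{them} \label{main theorem}
For every $n>2$ there are constants $c,C>0$ such that for all $0<x<\infty$ and $k\geq1$,
\begin{equation} \label{main estimate}
\limsup_{L\to\infty}\;\sup_\xi\;\frac1{2L^2}\sum_T\PP^\xi_L\big(|\gamma_T|\geq k\big)\;\leq\; Ce^{-ck},
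\end{equation}
where the sum is over the triangles of the rhombus. Consequently, if a Gibbs measure $\PP$ is invariant under a group of translations of finite index $q$ in $\TT$, then for every $T$
$$\PP\big(|\gamma_T|\geq k\big)\leq 2qCe^{-ck}.$$
\end{them}

In particular a periodic Gibbs measure has no infinite paths. By a union bound, the length of the longest loop surrounding a given face also has an exponential tail.

Below, $c$ and $C$ denote positive constants depending only on $n$, which may change from line to line. Terms such as $O(L)$ and $o(L^2)$ may depend on $x$ and on the other fixed parameters. Radii are rounded to integers when necessary.

We now describe the height presentation. Set
$$n=2\cosh\lambda,\qquad \psi(a)=\cosh\lambda a,\qquad \pi(a,b)=\frac{\psi(b)}{n\,\psi(a)}\quad (b=a\pm1),$$
where $\lambda>0$ and $a\in\ZZ$. Since $\psi(a+1)+\psi(a-1)=n\psi(a)$, the numbers $\pi(a,b)$ are the transition probabilities of a Markov chain. They are at least $\pi_0=e^{-\lambda}/n$, the probability $\pi(a,a+1)$ increases with $a$, and $\tanh\lambda a$ is a martingale for this chain.

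A {\em height function} is a map $h\colon\TT\to\ZZ$ whose values at adjacent sites differ by at most $1$. The edges of the hexagonal lattice separating different heights form a loop configuration, whose components are the {\em level lines} of $h$. A line separating heights $a$ and $a+1$ has {\em level} $a$.

\begin{defi} \label{def:g}
Let
$$g(a,a+1)=g(a+1,a)=\frac{(-1)^a}{\psi(a)\psi(a+1)}.$$
Let $t=(t_T)$ be a nonnegative function on the triangles. If the heights at the corners of $T$ are $a,a,b$ with $b\neq a$, set $g(T)=g(a,b)$ and give $T$ the weight
\begin{equation} \label{weights}
x\,\big(\psi(b)/\psi(a)\big)^{1/6}\,e^{t_Tg(T)}.
\end{equation}
If the three heights are equal, set $g(T)=0$ and give $T$ the weight $1$. The partition function $Z_L(t)$ is the sum, over the height functions vanishing outside $\Lambda_L$, of the product of these weights.
\end{defi}

Take $t=0$. A loop has six more convex turns than concave ones. If the heights just outside and just inside it are $a$ and $b$, its weight is therefore $x^{|\gamma|}\,n\,\pi(a,b)$. It follows that the level lines have the distribution $\PP_L$. Given the level lines $\omega$, the heights are obtained by starting from $0$ in the outer region and making an independent step of the chain $\pi$ on entering each loop. We denote the expectation over these steps by $\EE_\omega$, and the joint expectation by $\EE_L$. Thus
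\begin{equation} \label{ratio}
Z_L(t)/Z_L(0)=\EE_L\exp\sum_Tt_Tg(T).
\end{equation}
We write $G=\sum_Tg(T)$. The properties of $g$ that we need are
\begin{equation} \label{g properties}
\sum_b\pi(a,b)g(a,b)=0,\qquad |g(a,b)|\leq\min(1,Ce^{-2\lambda|a|}),\qquad g(0,1)=\frac2n .
\end{equation}

\begin{remark}
Summing over the heights inside a loop computes a partial trace in the Temperley-Lieb algebra. The first identity in (\ref{g properties}) says that $g$, regarded as a vertex with two Temperley-Lieb legs, is annihilated by a cap. So it factors through the second Jones-Wenzl projector, which is the image of an edge of the chromatic algebra under the homomorphism in \cite[section 6]{FK}. The proofs below use only (\ref{g properties}).
\end{remark}

Call a set $\Gamma$ of loops of $\omega$ {\em closed} if it contains every loop which surrounds one of its members.

\begin{lem} \label{pinning}
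For every closed set $\Gamma$ and every $t\geq0$,
$$\EE_\omega\exp\sum_Tt_Tg(T)\;\geq\;\prod_{\gamma\in\Gamma}\pi_0\exp\Big(\frac2n\sum_{T\in\gamma}t_T\Big).$$
\end{lem}

{\em Proof.} With probability at least $\pi_0^{|\Gamma|}$ the heights alternate between $0$ and $1$ across the loops of $\Gamma$. Given this event, $g=2/n$ on these loops, and $g$ has mean zero on each of the other loops. Apply Jensen's inequality. \qed

\section{The pressure and reflection positive states}
\label{sec:pressure}

In this section we restrict the heights to an interval $[-H,H]$. The corresponding partition functions are denoted by $Z^H$.

Given a set $\Lambda$ of sites, let $d(v)$ be the distance from $v$ to the complement of $\Lambda$, and put
\begin{equation} \label{clip}
\hat h(v)=\max\big(-d(v),\min(h(v),d(v))\big).
\end{equation}
This height function vanishes outside $\Lambda$, and inside $\Lambda$ it agrees with $h$ except in a layer of width $H$. Using this operation on both sides of a curve of length $L$, one may cut and paste configurations along the curve at the cost of a factor $e^{O(L)}$. It follows as usual that for a doubly periodic function $t$, the limit $p_H(t)$ of $\log Z^H(t)$ per triangle exists and is the same for rhombi and for rectangles.

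Translates of the rhombus tile the plane. Setting $h=0$ on their boundaries gives
\begin{equation} \label{tiling}
\log Z_L(t)\leq 2L^2p_H(t)\qquad {\rm for}\ H\geq L,
\end{equation}
where $t$ is extended periodically. For a constant $\eps\geq0$ define
$$p(\eps)=\sup_Hp_H(\eps),\qquad P(\eps)=p(\eps)-p(0).$$
By (\ref{tiling}) and the inequality $Z_L\geq Z_L^H$, we have $\log Z_L(\eps)=2L^2p(\eps)+o(L^2)$. In particular $0\leq P(\eps)\leq\eps$.

The lines $\{v_j=y\}$, $y\in\ZZ$, will be called {\em mirrors} of direction $j$. The reflections in them generate a group which contains the rotation by $2\pi/3$ about the origin and the translations by the lattice $\LL$ spanned by
$$\alpha_1=(2,-1,-1),\qquad\alpha_2=(-1,2,-1),\qquad\alpha_3=(-1,-1,2).$$
The vector $\alpha_j$ is perpendicular to the mirrors of direction $j$. The points of $\LL$ on a horizontal mirror are spaced by $\beta=(0,3,-3)$. A {\em strip} is the closed region between two parallel mirrors.

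\begin{prop} \label{chessboard}
Uniformly in $t\geq0$,
$$\EE_L\exp\sum_Tt_Tg(T)\leq\exp\Big(\sum_TP(t_T)+o(L^2)\Big).$$
\end{prop}

{\em Proof.} By (\ref{ratio}) and (\ref{tiling}), it suffices to show that for periodic $t$ the pressure $p_H(t)$ is at most the average of the numbers $p_H(t_T)$. The error term then comes only from $Z_L(0)$.

For a strip $\Sigma$ between two adjacent mirrors, let $t^\Sigma$ be the extension of $t|_\Sigma$ to the plane by repeated reflection. Consider a rectangle of width $W$ made of $W$ such strips. Its partition function is a matrix element of a product of transfer matrices $O_\Sigma$, so it is at most $\prod\|O_\Sigma\|$. Moreover $\|O_\Sigma\|^{2W}\leq{\rm tr}\,(O_\Sigma O_\Sigma^\top)^W$, and this trace is the partition function of $t^\Sigma$ on a cylinder. Cutting the cylinder and letting $W\to\infty$, we see that $p_H(t)$ is at most the average of $p_H(t^\Sigma)$ over the strips of a given direction. The overall average of $p_H(t_T)$ is unchanged by this operation.

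The function $t^\Sigma$ is determined by the sequence of its values along $\Sigma$. Along a strip of another direction, the triangles come in pairs exchanged by a mirror parallel to $\Sigma$, so one reads the same sequence with each term repeated twice. Apply the inequality $j$ more times, changing the direction each time. The resulting functions are constant on parallel bands of width $2^{j-1}$. Cutting along the edges of the bands shows that their pressure is at most the average of $p_H(t_T)$ plus $O(2^{-j})$. Let $j\to\infty$. \qed

\medskip

A function of finitely many heights is {\em supported} in a region if it depends only on the heights at sites of that region. Write $f^\theta$ for the image of $f$ under a reflection $\theta$.

\begin{prop} \label{state}
For every $H$ and $\eps\geq0$ there is a Gibbs measure $\mu$ for the weights (\ref{weights}), with $t\equiv\eps$ and $|h|\leq H$, which has the following properties. It is invariant under the reflection $\theta$ in every mirror, and $\mu(\bar f^\theta f)\geq0$ whenever $f$ is supported on one side of that mirror.
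\end{prop}

{\em Proof.} Let $\mu_N$ be the measure with zero heights outside the regular hexagon $\{v:|v_i-v_j|\leq2N\ \text{for all}\ i,j\}$, and let $\mu$ be a subsequential limit. Given the heights on a mirror through the origin, the two halves of the hexagon are independent, and their distributions are mirror images. This gives the required properties for these three mirrors. Every mirror is an $\LL$-translate of one of them. By rotational symmetry, it remains to prove that $\mu$ is invariant under the translation $\tau$ by $\alpha_1$.

Let $k=\lfloor N/4\rfloor$. Between the rows $v_1=\pm2k$ the hexagon has vertical sides. Let $S$ be the transfer matrix across two rows in this part. It has the form $OO^\top$, so $A=S/\|S\|$ satisfies $0\leq A\leq1$. Let $u$ be the vector of partition functions of the part above the row $2k$. The partition function of the hexagon is $\|S^ku\|^2$, and cutting and pasting gives
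$$\|u\|^2\|S\|^{2k}\leq\|u\|^2\,{\rm tr}\,S^{2k}\leq e^{O(N)}\|S^ku\|^2 .$$
Hence $\|u\|\leq K^k\|A^ku\|$, with $K\geq1$ independent of $N$.

If $F$ is supported in $|v_1|\leq2d$, then for a fixed integer $y$ and large $N$
$$\mu_N(\tau^yF)=\|A^ku\|^{-2}\,\big\langle A^{k+y-d}u,\,A_F\,A^{k-y-d}u\big\rangle,$$
where $A_F$ is a matrix of norm at most $\sup|F|$. Replace $u$ by its spectral projection to the interval $[1/(2K),1]$. This changes the right side by $O(2^{-k})$, and turns it into an entire function of $y$ bounded by a constant times $(2K)^{|{\rm Re}\,y|}$, uniformly in $N$. Passing to a limit, we obtain an entire function $\varphi$ with the same bound, such that $\varphi(y)=\mu(\tau^yF)$ for $y\in\ZZ$.

By Cartwright's theorem \cite[section 10.2]{B}, an entire function which is $O(e^{b|{\rm Re}\,y|})$ for some $b$ and is bounded on the integers is bounded on the real axis. So $\varphi$ is bounded on both axes. It is then bounded in each quadrant by the Phragm\'en-Lindel\"of principle, and therefore constant. \qed

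\section{Properties of the reflection inner product}
\label{sec:norms}

In this section and the next two, $\mu$ is the measure given by proposition \ref{state}. Our estimates will not depend on $x$.

For a closed half-plane $D$ bounded by a mirror, the form $\mu(\bar f^\theta f')$ on the functions supported in $D$ defines a Hilbert space ${\mathcal H}_D$. Let $\Sigma$ be a strip adjacent to $D$, and let $F$ be supported in $\Sigma$. Consider multiplication by $F$ as a map $O_F\colon{\mathcal H}_D\to{\mathcal H}_{\Sigma\cup D}$. Its adjoint is given by the mirror image of $\bar F$, so that
\begin{equation} \label{moments}
\big\langle f,(O_F^*O_F)^Mf\big\rangle=\mu(f'F_1F_2\cdots F_{2M}f).
\end{equation}
Here $F_1,\ldots,F_{2M}$ are the copies of $F$ in consecutive strips obtained by reflection and complex conjugation, and $f'$ is the mirror image of $\bar f$ beyond the last strip. By the Cauchy-Schwarz inequality the right side is log-convex in $M$, and it is at most $\sup|f|^2\sup|F|^{2M}$. It follows that $O_F$ is well defined and bounded. Its norm, denoted $\|F\|_\Sigma$, is given by
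\begin{equation} \label{growth}
\|F\|_\Sigma=\sup_f\;\lim_{M\to\infty}\mu(f'F_1\cdots F_{2M}f)^{1/2M}.
\end{equation}
Equivalently, $\|F\|_\Sigma$ is the supremum of $|\mu(f_-Ff_+)|$ over unit vectors $f_\pm$ on the two sides of $\Sigma$. We identify events with their indicator functions.

\begin{lem} \label{norm properties}
{\rm (1)} $\|F\|_\Sigma$ is a seminorm, invariant under the reflections, which decreases as $\Sigma$ grows. It satisfies $|\mu(F)|\leq\|F\|_\Sigma\leq\sup|F|$.

{\rm (2)} If the strips $\Sigma_i\subset\Sigma$ have disjoint interiors, then $\|\prod F_i\|_\Sigma\leq\prod\|F_i\|_{\Sigma_i}$.

{\rm (3)} If $\theta$ is the reflection in a side of $\Sigma$, then $\|F\bar F^\theta\|_{\Sigma\cup\theta\Sigma}=\|F\|^2_\Sigma$.

{\rm (4)} If $|F|\leq F'$, then $\|F\|_\Sigma\leq\|F'\|_\Sigma$. It suffices that this inequality hold for the conditional expectations of $F$ and $F'$, given the heights outside a finite set of sites in the interior of $\Sigma$.
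\end{lem}

{\em Proof.} Products of functions in consecutive strips correspond to compositions of operators, and $\|O_1\|\leq1$. This gives (1) and (2), and (3) is the identity $\|O^*O\|=\|O\|^2$. For (4), note that (\ref{moments}) is at most $\sup|f|^2\,\mu(F'_1\cdots F'_{2M})\leq\sup|f|^2\|F'\|_\Sigma^{2M}$, and use (\ref{growth}). Taking the conditional expectation does not change $O_F$. \qed

\medskip

For $F$ supported in $B(z,r)$, $z\in\TT$, let $\|F\|^j_{z,r}$ be its norm in the strip $|v_j-z_j|\leq r$, and let
$$\|F\|_{z,r}=\max_j\|F\|^j_{z,r}.$$
The next lemma compares the three directions.

\begin{lem} \label{directions}
If $F$ is supported in $B(z,r)$ and $\{i,j,k\}=\{1,2,3\}$, then
$$\big(\|F\|^i_{z,2r}\big)^2\leq\|F\|^j_{z,r}\,\|F\|^k_{z,r}.$$
\end{lem}

{\em Proof.} Compute the left side by (\ref{growth}). The copies of $F$ are centered at points spaced by $2r\alpha_i$, so their $j$-th coordinates are spaced by $2r$. The copies therefore lie in consecutive strips of direction $j$ and half-width $r$. A reflection of direction $i$ exchanges the directions $j$ and $k$, so their norms in these strips are alternately $\|F\|^j_{z,r}$ and $\|F\|^k_{z,r}$. Absorb into $f$ and $f'$ a number of copies independent of $M$, so that the others lie in a strip of direction $j$ separating $f$ from $f'$. Apply lemma \ref{norm properties}(2) and let $M\to\infty$. \qed

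\medskip

We record three consequences. For every $j$,
\begin{equation} \label{one direction}
\|F\|^2_{z,2r}\leq\|F\|^j_{z,r}\,\|F\|_{z,r}.
\end{equation}
Next, suppose $F,F'$ are supported in $B(z,r)$, $B(z',r)$, and $d=|z-z'|\geq4r$. Two of the coordinates of $z-z'$ are at least $d/2$ in absolute value. Using lemma \ref{norm properties}(2) in these directions and lemma \ref{directions} in the third, we get
\begin{equation} \label{two balls}
\|FF'\|_{z,4d}\leq\|F\|_{z,r}\,\|F'\|_{z',r}.
\end{equation}
Finally, let $E$ be an event supported in $B(z,r)$, on one side of a mirror through $z$. By (\ref{one direction}) and lemma \ref{norm properties}(3),
\begin{equation} \label{folding}
\|E\|^4_{z,2r}\leq\|E\cap E^\theta\|_{z,r}.
\end{equation}

Translation by $\alpha_j$ into the half-plane $\{v_j\geq0\}$ acts on its Hilbert space as the operator $S=O_1^*O_1$, where $O_1$ corresponds to a strip of width one. Thus $0\leq S\leq1$, and
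\begin{equation} \label{spectral}
\|S^a(1-S^b)\|\leq b/a\qquad(a,b\geq1).
\end{equation}
Widening a strip by two rows on each side replaces $O_F$ by $SO_FS$. Let $\tau_w$ denote translation by $w$. If $F$ is supported in $|v_j|\leq R$, then for large $R$ and $|a|\leq R/4$ it follows from (\ref{spectral}) that
\begin{equation} \label{shift}
\|\tau_{a\alpha_j}F-F\|^j_{0,2R}\leq\frac{C|a|}R\,\|F\|^j_{0,R}.
\end{equation}
Here $\|\cdot\|^j_{0,R}$ is used for any function supported in the strip $|v_j|\leq R$.

\section{Bounded functions of the height}
\label{sec:bounded}

The purpose of this section is to show that averages of a bounded function of the height are unlikely to jump. Fix a function $m\colon\ZZ\to[-1,1]$, and abbreviate $m(h(v))$ to $m(v)$. The constants in this section do not depend on $m$. Write $\nabla_jF=\tau_{\alpha_j}F-F$.

\begin{lem} \label{differences}
For $v\in\LL$ and $R\geq4$,
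$$\|\nabla_jm(v)\|_{v,R}\leq C/R,\qquad\|\nabla_i\nabla_jm(v)\|_{v,R}\leq C/R^2 .$$
\end{lem}

{\em Proof.} Suppose $\|F\|_{0,R}\leq CR^{-q}$, and put $b(R)=R^{q+1}\|\nabla_jF\|_{0,R}$. By (\ref{shift}), $\|\nabla_jF\|^j_{0,R}\leq CR^{-q-1}$. Then (\ref{one direction}) gives $b(2R)^2\leq Cb(R)$, so $b$ is bounded. Apply this to $F=m(0)$ with $q=0$, and then to its differences with $q=1$. \qed

\medskip

The first estimate in the lemma has the scaling of the gradient of a free field. For a bounded field it can be improved.

\begin{prop} \label{gradient}
For $v\in\LL$ and $R\geq4$,
$$\|\nabla_jm(v)\|_{v,R}\leq CR^{-1}(\log R)^{-1/12}.$$
\end{prop}

{\em Proof.} We may assume that $v=0$, $j=1$ and that $R$ is large. Write $\alpha=\alpha_1$ and $\|\cdot\|'=\|\cdot\|^1_{0,2R}$. Put
$$J=\lfloor\tfrac12\log_2R\rfloor,\qquad\kappa=J^{-1/6},\qquad W=\lceil\kappa R\rceil .$$
For $r\in\{2,4,\ldots,2^J\}$ define
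$$f_r=\frac1r\sum_{a=1}^r\big(m(a\alpha)-m(-a\alpha)\big),\qquad F_r=\frac1W\sum_{b=0}^{W-1}\tau_{b\beta}f_r .$$
The function $f_r$ is a positive combination of the differences $\nabla_1m(a\alpha)$, $|a|\leq r$, with total weight $r+1$. By lemma \ref{differences}, $\|f_r\|_{0,s}\leq Cr/s$ for $s\geq8r$. The average
$$F=\frac1J\sum_r\frac{F_r}{r+1}$$
is a convex combination of translates of $\nabla_1m(0)$ by vectors of length at most $C\kappa R$. The second estimate in lemma \ref{differences} gives
\begin{equation} \label{approximation}
\|F-\nabla_1m(0)\|'\leq C\kappa/R .
\end{equation}

We first show that the squares $F_r^2$ are small on average. The function $f_r$ is obtained from the sequence $m(a\alpha)$ by a convolution, whose Fourier multiplier is at most $C\min(r|\xi|,1/(r|\xi|))$ for $|\xi|\leq\pi$. The squares of these multipliers have a bounded sum over $r$. Since $|m|\leq1$, Plancherel's theorem gives the pointwise inequality
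$$2^{-J}\sum_{a=1}^{2^J}\tau_{a\alpha}\sum_rf_r^2\leq C .$$
By (\ref{shift}), removing the translations changes the norm by at most $CJ2^J/R$. Hence $\|\sum_rf_r^2\|'\leq C$. For $K=\sqrt J$ we have, again pointwise,
$$F_r^2\leq\frac{2Kr+1}{W^2}\sum_b\tau_{b\beta}f_r^2\;+\;\frac1{W^2}\sum_{|b-b'|>Kr}\tau_{b\beta}f_r\cdot\tau_{b'\beta}f_r .$$
By (\ref{two balls}), a term of the last sum has norm at most $Cr^2/|b-b'|^2$. Horizontal translations preserve $\|\cdot\|'$. Therefore
\begin{equation} \label{squares}
\Big\|\frac1J\sum_r\frac{F_r^2}{r+1}\Big\|'\leq\frac CW\Big(\frac KJ+\frac1K\Big)\leq\frac C{\kappa R\sqrt J}.
\end{equation}

Now let $f$ be a unit vector supported in $v_1\geq2R$, let $\theta$ be the reflection in $v_1=0$, and consider the functional $\Phi(X)=\mu(\bar f^\theta Xf)$. Let $f_0$ be the translate of $f$ to the half-plane $v_1\geq0$. Then $\Phi(1)=\|S^Rf_0\|^2$. For real $s$ the function $e^{isF_r}$ has modulus one and is supported in $|v_1|\leq2r$, so $|\Phi(e^{isF_r})|\leq\|S^{R-r}f_0\|^2$. By (\ref{spectral}),
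$${\rm Re}\,\Phi(e^{isF_r}-1)\leq 2r/R .$$
Since $F_r$ is real and odd under $\theta$, the number $\Phi(F_r)$ is purely imaginary. Also $|e^{isF_r}-1-isF_r|\leq s^2F_r^2/2$. Divide by $r+1$, average over $r$, and estimate the averaged remainder by lemma \ref{norm properties}(4) and (\ref{squares}). For the appropriate sign of $s$ this gives
$$|s|\,|\Phi(F)|\leq\frac2R+\frac{Cs^2}{\kappa R\sqrt J}.$$
Taking $|s|=J^{1/6}$, we find $|\Phi(F)|\leq CR^{-1}J^{-1/6}$. The norm of an operator is at most twice its numerical radius, so $\|F\|'$ satisfies the same bound. By (\ref{approximation}), so does $\|\nabla_1m(0)\|'$. The proposition follows from (\ref{one direction}) and lemma \ref{differences}. \qed

\medskip

Consider the horizontal averages
$$\bar m_\ell(v)=\frac1\ell\sum_{b=0}^{\ell-1}m(v+b\beta).$$

\begin{cor} \label{averages}
For $j=2,3$ and $\ell\geq2$,
$$\big\|\big(\bar m_\ell(\ell\alpha_j)-\bar m_\ell(0)\big)^2\big\|_{0,30\ell}\leq C(\log\ell)^{-1/18}.$$
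\end{cor}

{\em Proof.} The square equals $\ell^{-2}\sum_{b,b'}d_bd_{b'}$, where $d_b=m(b\beta+\ell\alpha_j)-m(b\beta)$. Put $\eta=(\log\ell)^{-1/18}$. The terms with $|b-b'|\leq\eta\ell$ contribute at most $C\eta$. Each of the other products $d_bd_{b'}$ is a sum of $\ell^2$ terms $\nabla_jm(v)\nabla_jm(v')$ with $\eta\ell\leq|v-v'|\leq5\ell$. By (\ref{two balls}) and proposition \ref{gradient}, its norm is at most $C\eta^{-2}(\log\ell)^{-1/6}=C\eta$. \qed

\medskip

We now use many scales at once. Let ${\mathcal S}_r$ be the set of powers of $5$ between $\sqrt r$ and $r/1000$. For $u\in\LL$, let $\Jump(u,r,\delta,\rho)$ be the event that
\begin{equation} \label{jump}
\big|\bar m_\ell(u+100\ell\beta)-\bar m_\ell(u-100\ell\beta)\big|\geq\delta
\end{equation}
for at least a fraction $\rho$ of the scales $\ell\in{\mathcal S}_r$.

\begin{prop} \label{no jumps}
Given $\rho,K>0$ there is $C(\rho,K)$ such that for $0<\delta\leq1$,
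$$\|\Jump(u,r,\delta,\rho)\|_{u,r}\leq r^{-K}\qquad\text{whenever}\quad\log r\geq C(\rho,K)\,\delta^{-36}.$$
\end{prop}

{\em Proof.} Take $u=0$. Since $\alpha_1=\beta-2\alpha_2=-\beta-2\alpha_3$, the point $100\ell\alpha_1$ is reached from $100\ell\beta$ in $200$ steps $-\ell\alpha_2$, and from $-100\ell\beta$ in $200$ steps $-\ell\alpha_3$. If (\ref{jump}) holds, then $\bar m_\ell$ changes by at least $\delta/400$ in some step of one of these two chains. By corollary \ref{averages}, for the first chain this event has norm at most
$$\eta=C\delta^{-2}(\log r)^{-1/18}$$
in the strip $70\ell\leq-v_3\leq330\ell$. These strips are disjoint for different $\ell\in{\mathcal S}_r$. The same holds for the second chain, with $v_2$ in place of $v_3$.

On the event $\Jump$, one of the two chains accounts for at least $\rho|{\mathcal S}_r|/2$ scales. Sum over the choices of the chain and of the scales, and apply lemma \ref{norm properties}(2) and (\ref{one direction}). If $\eta\leq1$, the norm is at most $2^{|{\mathcal S}_r|+1}\eta^{\rho|{\mathcal S}_r|/4}$. Since $|{\mathcal S}_r|\geq c\log r$, this is at most $r^{-K}$ once $\eta$ is small enough in terms of $\rho$ and $K$. \qed

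\section{Level lines in the reflection positive states}
\label{sec:lines}

In this section we prove that long level lines are rare under $\mu$, provided $\eps$ is small. The dependence on the level will be important in section \ref{sec:gaussian}.

\begin{prop} \label{short lines}
There is a constant $C_1$ with the following property. Let $a\in\ZZ$ and $L_a=\exp(C_1e^{\lambda|a|/3})$. If $\eps\leq1/L_a$ and $H\geq L_a$, then for all $T$ and all $k\geq L_a$,
$$\mu\big(\gamma_T\ \text{has level}\ a\ \text{and}\ |\gamma_T|\geq k\big)\leq Ck^{-5}.$$
\end{prop}

Let $\Cross_a(z,r)$ be the event that a line of level $a$ joins $B(z,r)$ to the boundary of $B(z,3r)$, and set
$$\zeta_a(r)=\sup_z\|\Cross_a(z,r)\|_{z,40r}.$$
The first step is to close up a crossing into a loop. Let $o$ be a site, and let $y$ be one of the two points at distance $r-\frac12$ from $o$ on the horizontal mirror through $o$. Denote by $\Ring$ the following event: the level line through $y$ is a loop contained in $B(o,2r-1)$, the height just outside it is $a$ or $a+1$, and it meets the mirror at no other point at distance less than $r$ from $y$.

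\begin{lem} \label{closing}
$\zeta_a(r)\leq Cr^2\sup_{o,y}\|\Ring\|^{1/64}_{o,4r}$.
\end{lem}

{\em Proof.} Follow the line until it first reaches the boundary of $B(z,3r)$. By symmetry, suppose that this happens on the side $v_1=z_1+3r$. Let $y$ be its last crossing of the mirror $v_1=z_1+r$ before that time. Consider the equilateral triangle of side $2r-1$ above this mirror, whose base has midpoint $y$. The line leaves the triangle through a point $y'$ of one of the two other sides. Let $o$ be the corner where that side meets the base. Thus $\Cross_a(z,r)$ is covered by $Cr^2$ events $E$, each stating that an arc of level $a$ joins given points $y,y'$ inside such a triangle.

The three mirrors through $o$ divide the plane into six sectors. Number them cyclically so that $E$ is supported in sector $1$, and let $E_i$ be the image of $E$ in sector $i$ under the group generated by these reflections. Apply (\ref{folding}) three times. The first reflection passes from $E_1$ to $E_1\cap E_2$. The second passes to $E_1\cap\cdots\cap E_4$, which is contained in $E_1\cap E_2\cap E_3$. The third passes from the latter event to $E_1\cap\cdots\cap E_6$. The result is
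$$\|E\|^{64}_{o,32r}\leq\|E_1\cap\cdots\cap E_6\|_{o,4r}.$$
On the last event the six arcs join to form a loop. It meets the horizontal mirror only at $y$ and at one point on the other side of $o$, so $\Ring$ holds. \qed

\medskip

Assume from now on that
\begin{equation} \label{range}
\eps\leq r^{-2},\qquad H\geq|a|+3r .
\end{equation}
On the event $\Ring$, condition on the loop $\gamma$ through $y$, on the heights outside $\gamma$, and on the positions of all loops inside $\gamma$. We refer to this information as the {\em data}. Let $b\in\{a,a+1\}$ be the height just outside $\gamma$. The restriction $|h|\leq H$ has no effect inside $\gamma$, and the factors $e^{\eps g(T)}$ there have a product between $1/C$ and $C$. So the conditional law of the heights inside $\gamma$ agrees, up to a bounded factor, with the Markov chain $\pi$ started from $b$.

Suppose that $E_1,E_2,\ldots$ are events supported in $B(o,4r)$, and that for any data one of the $E_i$ has probability at least $q_i$ under this chain. Lemma \ref{norm properties}(4), applied to the sites of $B(o,2r-1)$, then gives
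\begin{equation} \label{resampling}
\|\Ring\|_{o,4r}\leq C\sum_iq_i^{-1}\|E_i\|_{o,4r}.
\end{equation}

Let $h^\pm$ be the heights produced by the chain when its first step, across $\gamma$, is to $b\pm1$. Since $\pi(a,a+1)$ increases with $a$, they can be coupled so that
\begin{equation} \label{coupling}
h^+\geq h^-+2\quad\text{at all sites inside}\ \gamma .
\end{equation}
The probability of an event under the chain is at least $\pi_0$ times the probability that it holds for one of $h^+,h^-$.

Choose $u\in\LL$ on the horizontal mirror, within distance $2$ of $y$. For each $\ell\in{\mathcal S}_r$, one of the two averages in (\ref{jump}) is taken outside $\gamma$ and is determined by the data. The other is taken over a set $I_\ell$ of $\ell$ sites inside $\gamma$. Denote its values for $h^\pm$ by $Y^\pm_\ell$. If $Y_\ell^+-Y_\ell^-\geq2\delta$, then (\ref{jump}) holds for at least one of $h^+,h^-$.

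\begin{lem} \label{level zero}
For every $K$ there is $C_K$ such that $\zeta_0(r)\leq C_Kr^{-K}$ whenever (\ref{range}) holds with $a=0$.
\end{lem}

{\em Proof.} Take $m(h)=\tanh\lambda h$ and $\delta=\frac14\tanh\lambda$. By (\ref{coupling}), $0\leq Y_\ell^+-Y_\ell^-\leq2$. Since $m$ is a martingale, the mean of this difference is $m(b+1)-m(b-1)\geq4\delta$. So the difference is at least $2\delta$ with probability at least $\delta$. With probability at least $\delta/2$, this happens for at least a fraction $\delta/2$ of the scales. In that case $\Jump(u,r,\delta,\delta/4)$ holds for one of $h^+,h^-$. The lemma follows from (\ref{resampling}), proposition \ref{no jumps} and lemma \ref{closing}. \qed

\medskip

At level $a$ the same argument would use $\delta$ of order $e^{-2\lambda|a|}$, which is too small for our purposes. We use instead a function $m$ adapted to the level, and control the nesting of loops by the lemma just proved.

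\begin{lem} \label{all levels}
There is $C_2$ such that $\zeta_a(r)\leq r^{-100}$ whenever $\log r\geq C_2e^{\lambda|a|/3}$ and (\ref{range}) holds.
\end{lem}

{\em Proof.} By lemma \ref{closing} it suffices to bound the norm of $\Ring$ by $r^{-K_0}$, for a fixed large $K_0$. Set
$$d=|a|+3,\qquad N=\lceil N_0e^{\lambda|a|/108}\rceil,\qquad s=r^{1/4},\qquad M=\lceil\log r\rceil,$$
where the constant $N_0$ is chosen below, large enough that $N\geq2d$. Give $\gamma$ depth $1$, the outermost loops inside it depth $2$, and so on. There is a walk of $d$ steps starting from $b$ whose last step is between $0$ and $1$. By following this walk, any $j$ given loops of depth $d$ all receive level $0$ with probability at least $\pi_0^{dj}$. Call a site {\em deep} if it is surrounded by a loop of depth $N$. We distinguish three kinds of data.

(i) For every $\ell\in{\mathcal S}_r$, at most half of the sites of $I_\ell$ are deep. Let $m(h)$ be $(h-a)/N$, truncated to $[-1,1]$. At a site which is not deep we have $|h^\pm-a|\leq N$. So (\ref{coupling}) gives $Y_\ell^+-Y_\ell^-\geq1/N$ for every $\ell$. Thus $\Jump(u,r,1/(2N),1/2)$ has probability at least $\pi_0$. By proposition \ref{no jumps}, its norm is less than any prescribed power of $1/r$ if $C_2$ is large, since $N^{36}\leq(2N_0)^{36}e^{\lambda|a|/3}$.

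(ii) Some loop of depth $d$ has diameter at least $s$. With probability at least $\pi_0^d$ it has level $0$, and then $\Cross_0(z,s/10)$ holds for some $z\in B(o,2r)$. The contribution to (\ref{resampling}) is at most $C_K\pi_0^{-d}r^2s^{-K}$ for any $K$, by lemma \ref{level zero}. Since $\pi_0^{-d}\leq r$, this is again small enough.

(iii) All loops of depth $d$ have diameter less than $s$, and more than half of the sites of some $I_\ell$ are deep. Apart from fewer than $4M$ sites, $I_\ell$ is a disjoint union of arithmetic progressions of length $4M$ with step $\lfloor\ell/4M\rfloor\beta$. One of these progressions contains $M$ deep sites. There are at most $r2^{4M}$ possibilities for this set of sites.

The loop of depth $d$ around a deep site has diameter at least $N/2$. So with probability at least $\pi_0^{dM}$, each of the $M$ sites $v$ is surrounded by a loop of level $0$ whose diameter is between $N/2$ and $s$. A loop around $v$ with diameter between $j$ and $2j$ produces one of a bounded number of events $\Cross_0(z,j/10)$. Summing over dyadic $j$ and using lemma \ref{level zero}, we see that the event at $v$ has norm at most $C_KN^{-K}$ in $B(v,Cs)$. The spacing of the $M$ sites is much larger than $s$, so these balls lie in disjoint strips of direction $2$. By lemma \ref{norm properties}(2) and (\ref{one direction}), the contribution to (\ref{resampling}) is at most
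$$Cr\,2^{4M}\,\pi_0^{-dM}\big(C_KN^{-K}\big)^{M/2}.$$
Choose $K$ so that $K\lambda/216\geq\log(1/\pi_0)$, and then choose $N_0$ large. This makes the contribution less than any prescribed power of $1/r$, uniformly in $a$. Finally choose $C_2$ as required in (i) and (ii). \qed

\medskip

{\em Proof of proposition \ref{short lines}.} We first note that for all $r$, with no assumption on $\eps$,
\begin{equation} \label{renormalization}
\zeta_a(1000r)\leq C\zeta_a(r)^2 .
\end{equation}
Indeed, a crossing at scale $1000r$ advances by at least $2000r$ in one of the coordinates $v_j$. It therefore produces four events $\Cross_a(z_i,r)$ whose centers have $j$-th coordinates differing by at least $100r$. The centers may be taken in a fixed grid of mesh comparable to $r$, so there is a bounded number of choices. Now apply lemma \ref{norm properties}(2) and (\ref{one direction}).

Take $R=\lceil L_a^{1/3}\rceil$. If $C_1$ is large, lemma \ref{all levels} applies with $r=R$, and (\ref{renormalization}) gives
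$$\zeta_a(1000^iR)\leq R^{-50\cdot2^i}\qquad(i\geq0).$$
A line through $T$ of diameter at least $10r$ produces the event $\Cross_a(z,r)$, where $z$ is a corner of $T$. Hence for $s\geq10R$, the probability that $\gamma_T$ has level $a$ and diameter at least $s$ is at most $s^{-10}$. A line of length $k$ has diameter at least $c\sqrt k$, and this proves the proposition. \qed

\section{A Gaussian bound for the pressure}
\label{sec:gaussian}

We now return to partition functions. The main result of this section is the following.

\begin{them} \label{gaussian theorem}
There is a constant $C_0$, depending only on $n$, such that $P(\eps)\leq C_0\eps^2$ for all $\eps\geq0$.
\end{them}

Proposition \ref{short lines} controls the loops whose length is large compared with $L_a$. The remaining ones will be estimated in terms of $P$ itself. For $a\in\ZZ$ and $k\geq0$ let
$$W_{a,k}=2^{-k}\sum|\gamma|,$$
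where the sum is over the loops of level $a$ and length at least $2^k$.

\begin{lem} \label{rebasing}
Let $t=2^{-k}$ and $N=C_3(k+|a|+1)$, where $C_3$ is a large constant. Then for every $\omega$,
$$\EE_\omega\,e^{W_{a,k}}\leq e^{2L^2t^2}\;\EE_\omega\,e^{nNtG}.$$
\end{lem}

{\em Proof.} Let $\kappa=\log(1/\pi_0)$, and let $\Gamma$ be a closed set of loops maximizing $\sum_{\gamma\in\Gamma}(Nt|\gamma|-\kappa)$. The maximum is nonnegative, so lemma \ref{pinning} gives
$$\EE_\omega\,e^{nNtG}\geq\exp\sum_{\gamma\in\Gamma}\big(2Nt|\gamma|-\kappa\big)\geq\exp\sum_{\gamma\in\Gamma}t|\gamma| .$$
This accounts for the contribution of $\Gamma$ to $W_{a,k}$.

Let $A$ be a set of loops not in $\Gamma$. Let $\bar A$ consist of these loops and of the loops outside the set $\Gamma$ which surround them. Since $\Gamma\cup\bar A$ is closed, maximality implies $\kappa|\bar A|\geq Nt\sum_{\gamma\in A}|\gamma|$. Condition on the steps across the loops of $\Gamma$. The probability of a given choice of steps across $\bar A$ is $n^{-|\bar A|}$ times a product of ratios of values of $\psi\geq1$. The numerator for a loop cancels against a denominator, unless this loop surrounds no other loop of $\bar A$, in which case it belongs to $A$. So the probability that all loops of $A$ have level $a$ is at most
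$$(2/n)^{|\bar A|}\,\psi(|a|+1)^{|A|}\leq\prod_{\gamma\in A}\psi(|a|+1)\,e^{-cNt|\gamma|}.$$
Expand the exponential of the remaining part of $W_{a,k}$ as a sum over sets $A$. Its conditional expectation is at most
$$\prod_{|\gamma|\geq1/t}\Big(1+\psi(|a|+1)\,e^{(1-cN)t|\gamma|}\Big)\leq(1+t^2)^{2L^2}$$
if $C_3$ is large. \qed

\medskip

{\em Proof of theorem \ref{gaussian theorem}.} Put
$$\phi(s)=\min(s,s^2),\qquad\delta_a=e^{-2\lambda|a|},\qquad\Theta(t)=\sup_{s\geq t}P(s)/s^2\leq1/t .$$
Fix a small $\eps>0$, and let ${\mathcal A}$ be the finite set of levels $a$ with $L_a\leq1/\eps$. Let $H\geq1/\eps$. For a height function vanishing outside $\Lambda_L$, define
$$Y=\sum_{a\in{\mathcal A}}\delta_a\sum_\gamma\phi(\eps|\gamma|),$$
where the inner sum is over the loops of level $a$ and length at least $L_a$.

Sample $h$ from $\mu$, and let $\hat h$ be given by (\ref{clip}) for $\Lambda=\Lambda_L$. The loops of $\hat h$ which avoid the boundary layer are loops of $h$. Since $\sum_\gamma|\gamma|^2=\sum_T|\gamma_T|$, proposition \ref{short lines} shows that their expected contribution to $Y$ is at most $C\eps^2L^2$. By the same proposition, the other loops with levels in ${\mathcal A}$ have expected total length $o(L^2)$. Therefore, for a suitable constant $C$ and large $L$, the event ${\mathcal G}=\{Y\leq C\eps^2L^2\}$ holds for $\hat h$ with probability at least $1/2$. By the Gibbs property and cutting and pasting, the configurations in ${\mathcal G}$ carry at least a fraction $e^{-O(L)}$ of $Z^H_L(\eps)$. Dropping the restriction $|h|\leq H$, we obtain
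\begin{equation} \label{transfer}
2L^2\big(p_H(\eps)-p(0)\big)\leq\log\EE_L\big[e^{\eps G}\,1_{\mathcal G}\big]+o(L^2).
\end{equation}

Given $\omega$, reveal the steps of the chain from the outer loops to the inner ones. By (\ref{g properties}), the contribution $X$ of a loop $\gamma$ with outer height $b$ to $\eps G$ has conditional mean zero, and $|X|\leq C\delta_b\,\eps|\gamma|$. So the conditional expectation of $e^{2X}$ is at most $\exp(C\delta_b\,\phi(\eps|\gamma|))$. The level $a(\gamma)$ differs from $b$ by at most $1$. It follows that $\EE_L\,e^{2\eps G-2V}\leq1$, where
$$V=C\sum_\gamma\delta_{a(\gamma)}\,\phi(\eps|\gamma|).$$
By the Cauchy-Schwarz inequality,
\begin{equation} \label{compensator}
\EE_L\big[e^{\eps G}1_{\mathcal G}\big]\leq\EE_L\big[e^{2V}1_{\mathcal G}\big]^{1/2}.
\end{equation}

Consider a loop of level $a$ which is not counted in $Y$, and let $k$ be the largest integer with $2^k\leq\min(|\gamma|,1/\eps)$. Then $2^k\leq\min(L_a,1/\eps)$, and $\phi(\eps|\gamma|)\leq2(\eps2^k)^2\,2^{-k}|\gamma|$. Hence
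$$2V\leq CY+\sum_{a,k}w_{a,k}W_{a,k},\qquad w_{a,k}=C\delta_a(\eps2^k)^2,$$
where the sum is over the pairs with $2^k\leq\min(L_a,1/\eps)$. The sum of the weights $w_{a,k}$ is at most $C\sum_a\delta_a\min(1,\eps L_a)^2$, which is at most $1$ when $\eps$ is less than some $\eps_0=\eps_0(n)$. So H\"older's inequality applies. By lemma \ref{rebasing} and (\ref{tiling}),
$$\log\EE_L\,e^{W_{a,k}}\leq CL^2\,4^{-k}\Big(1+(k+|a|+1)^2\,\Theta(2^{-k})\Big)+o(L^2),$$
uniformly in $a$ and $k$. In the range of summation we have $k+|a|+1\leq Ce^{\lambda|a|/3}$ and $\Theta(2^{-k})\leq\min(\Theta(\eps),L_a)$.

Substitute these estimates in (\ref{compensator}) and (\ref{transfer}), and let $L\to\infty$ and then $H\to\infty$. The result is
$$\frac{P(\eps)}{\eps^2}\leq C+C\sum_ae^{-\lambda|a|}\min\big(\Theta(\eps),L_a\big)\qquad(\eps\leq\eps_0).$$
Use the bound $\Theta(\eps)$ for the terms with $|a|>a_0$ and the bound $L_a$ for the others. If the constant $a_0$ is large enough, this gives $P(\eps)/\eps^2\leq C+\frac12\Theta(\eps)$. The function $\Theta$ is finite and nonincreasing, and $P(\eps)/\eps^2\leq1/\eps_0$ for $\eps\geq\eps_0$. It follows that $\Theta(\eps)\leq C+\frac12\Theta(\eps)$ for all $\eps>0$, so $\Theta$ is bounded. \qed

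\medskip

Combining the theorem with proposition \ref{chessboard}, we get the following.

\begin{cor} \label{gaussian corollary}
Uniformly in $t\geq0$,
$$\EE_L\exp\sum_Tt_Tg(T)\leq\exp\Big(C_0\sum_Tt_T^2+o(L^2)\Big).$$
\end{cor}

\section{The lengths of loops}
\label{sec:lengths}

Lemma \ref{pinning} and corollary \ref{gaussian corollary} together say that a loop is unlikely to spend a long time in a set of small area. To use this we need to find such a set for every long loop, without having too many sets to choose from.

\begin{lem} \label{test functions}
There are constants $c_0,k_0>0$ with the following property. For every triangle $T_0$ there is a countable family of finitely supported functions $t\geq0$, with weights $w(t)$ whose sum is at most $1$, such that every loop $\gamma$ through $T_0$ of length at least $k_0$ satisfies
\begin{equation} \label{gain}
\pi_0\,w(t)\,\exp\Big(\frac2n\sum_{T\in\gamma}t_T-C_0\sum_Tt_T^2\Big)\geq e^{2c_0|\gamma|}
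\end{equation}
for some $t$ in the family.
\end{lem}

{\em Proof.} Distances in this proof are Euclidean. Let $k=|\gamma|$, and traverse $\gamma$ once, starting from the center $z_0$ of $T_0$. For $r\geq1$, let $z_{i+1}$ be the first point after $z_i$ at distance $r$ from $z_i$, and let $N(r)$ be the number of such steps completed. Then $rN(r)\leq k$. Fix a large constant $K$ and a small constant $\delta$, to be specified below, and put $M=\lceil16/\delta^2\rceil$. Choose $J$ so that $(1+\delta^2/4)^J>K$.

Suppose first that $rN(r)\leq k/K$ for $r=M^J$. We may assume $k\geq Kr$, so that $N(r)+1\leq2k/(Kr)$. Round the points $z_i$ to a square grid of mesh $r$ through $z_0$. Let $t=1/r$ on the triangles whose centers are within distance $2r$ of a rounded point, and $t=0$ elsewhere. Then
$$\sum_{T\in\gamma}t_T=k/r,\qquad\sum_Tt_T^2\leq C(N(r)+1),$$
and for a given value of $N(r)$ there are at most $C^{N(r)}$ possible functions $t$. We may therefore assign weights of total mass $1/2$ to the functions of this kind, with $\log(1/w(t))\leq C(N(r)+1)$. The logarithm of the left side of (\ref{gain}) is at least $(2/n-C/K)\,k/r-C$. This is sufficient if $K$ and $k_0$ are large.

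Suppose now that $M^JN(M^J)>k/K$. Call a step of size $R$ {\em straight} if between its endpoints $\gamma$ stays within distance $\delta R$ of the segment joining them. Compare the steps of size $R$ with those of size $r=R/M$. If $\gamma$ moves a distance $d$ during some time interval, then at least $d/r-2$ steps of size $r$ end in that interval. So every step of size $R$ contains at least $M-4$ such endpoints. A step which is not straight contains at least $M(1+\delta^2)-4$ of them, since it passes through a point whose distances to its two ends have sum at least $R(1+\delta^2)$. Consequently, if fewer than half of the steps of size $R$ are straight,
$$rN(r)\geq(1+\delta^2/4)\,RN(R).$$
This cannot happen for all of $R=M^J,\ldots,M$, because $N(1)\leq k$. For the largest $R$ in this list at which it fails, at least half of the steps are straight and $RN(R)>k/K$.

Round the points $z_i$ at this scale to a square grid of mesh $\delta R$ through $z_0$. Let $t=1/(R\sqrt\delta)$ on the triangles whose centers are within distance $3\delta R$ of a segment joining the rounded ends of a straight step, and $t=0$ elsewhere. Each straight step visits at least $R$ triangles, and its segment contributes at most $C\delta R^2$ triangles to the support. Thus
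$$\sum_{T\in\gamma}t_T\geq\frac{N(R)}{2\sqrt\delta},\qquad\sum_Tt_T^2\leq CN(R).$$
For given $R$ and $N(R)$ there are at most $(C/\delta^2)^{N(R)}$ choices of the rounded points and of the set of straight steps. Assign weights of total mass $1/2$ with $\log(1/w(t))\leq CN(R)\log(1/\delta)+\log(2J)$. If $\delta$ is small enough, the logarithm of the left side of (\ref{gain}) is at least $N(R)-\log(2J/\pi_0)$. Since $N(R)\geq k/(KM^J)$, the lemma follows. \qed

\medskip

{\em Proof of theorem \ref{main theorem}.} We may assume that $k$ is large. Given a configuration $\omega$ with empty boundary conditions, let ${\mathcal N}$ be the total length of its loops of length at least $k$. Let $\Gamma$ consist of these loops and of all loops surrounding them. This set is closed, and its members have length at least $c\sqrt k\geq k_0$.

For each $\gamma\in\Gamma$ choose a triangle on $\gamma$, called its root, and a function $t^\gamma$ as in lemma \ref{test functions}. Let $t=\max_\gamma t^\gamma$. Then $\sum_Tt_T^2\leq\sum_\gamma\sum_T(t_T^\gamma)^2$, so lemma \ref{pinning} and (\ref{gain}) give
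$$\exp\Big(2c_0\sum_{\gamma\in\Gamma}|\gamma|\Big)\leq\prod_{\gamma\in\Gamma}w(t^\gamma)\cdot e^{-C_0\sum t_T^2}\;\EE_\omega\,e^{\sum t_Tg(T)}.$$
Let ${\mathcal R}$ be the set of roots of the loops of length at least $k$, and let ${\mathcal R}'$ be the set of the other roots. The root of a loop $\gamma$ of the second kind is within distance $|\gamma|$ of ${\mathcal R}$. Therefore
$$e^{c_0{\mathcal N}}\leq e^{-c_0k|{\mathcal R}|}\prod_{T\in{\mathcal R}'}e^{-c_0\,{\rm dist}(T,{\mathcal R})}\prod_{\gamma\in\Gamma}w(t^\gamma)\cdot e^{-C_0\sum t_T^2}\;\EE_\omega\,e^{\sum t_Tg(T)}.$$
Bound the right side by its sum over all possible sets ${\mathcal R},{\mathcal R}'$ and all choices of one function for each root. The range of this sum does not depend on $\omega$. Take the expectation and apply corollary \ref{gaussian corollary} to each term. The weights $w$ sum to at most $1$ at each root, and the sum over ${\mathcal R}'$ is at most $C^{|{\mathcal R}|}$. Hence
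\begin{equation} \label{exponential moment}
\EE_L\,e^{c_0{\mathcal N}}\leq e^{o(L^2)}\big(1+Ce^{-c_0k}\big)^{2L^2}.
\end{equation}

Now consider a boundary condition $\xi$. A configuration in the support of $\PP_L^\xi$ is the boundary of a set of sites $U$, whose part outside $\Lambda_L$ is fixed. Replacing $U$ by $U\cap\Lambda_L$ gives a bijection onto the support of $\PP_L$. It changes only edges on the boundary of $\Lambda_L$, so it changes probabilities by a factor $e^{O(L)}$, uniformly in $\xi$. A triangle with $|\gamma_T|\geq k$ whose distance from the boundary exceeds $k+2$ still lies on a loop of length at least $k$ after this change. By Jensen's inequality and (\ref{exponential moment}),
$$c_0\sum_T\PP_L^\xi\big(|\gamma_T|\geq k\big)\leq CL^2e^{-c_0k}+o(L^2).$$
This proves (\ref{main estimate}).

The same bound holds for any Gibbs measure, by averaging over $\xi$. If the measure is invariant under a group of translations of index $q$, then the triangles form $2q$ orbits of equal density, and the last statement of the theorem follows. \qed

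\begin{remark}
The theorem also shows that translation-invariant Gibbs measures exist for all $n>2$ and $x>0$. Average $\PP_L$ over the translations by $-v$, $v\in\Lambda_L$, and take a subsequential limit. By (\ref{main estimate}) the limit has no infinite paths. The conditional distributions $\PP^\xi_L$ are continuous in $\xi$ at configurations without infinite paths, so the limit is a Gibbs measure.
\end{remark}

\section{Concluding remarks and questions}
\label{sec:questions}

We close with some problems which are left open by these results.

\subsection{} The estimates of \cite{GM} and \cite{DPSS} hold at each vertex of a finite domain with suitable boundary conditions, and the conjecture is often stated in this form. Theorem \ref{main theorem} is derived from a bound on the pressure, which does not detect what happens near a single vertex or along the boundary. Does the estimate hold at every vertex of every domain with empty boundary conditions, for all $n>2$? A related problem is \cite[Question 1.3]{DPSS}, which asks about the weight of configurations with an additional open path.

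\subsection{} The rate $c$ is independent of $x$, but our proof gives a very poor lower bound for it as $n$ decreases to $2$. The main loss is the logarithmic rate in proposition \ref{gradient}. It would be interesting to determine the true behavior of the worst rate over $x$.

\subsection{} Sections \ref{sec:norms} and \ref{sec:bounded} apply to any Gibbs measure with finitely many states which is reflection positive in the three directions of $\TT$. The loops enter only through the possibility of changing the height inside a closed curve. It is natural to ask for an analogue of theorem \ref{main theorem} for the nets of the chromatic algebra when $Q>4$. In this case the trace pairing is positive definite \cite{FK}, but the domain walls branch, and it is not clear what should replace the observable $g$.

\end{document}
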